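\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\fT}{\mathfrak T}
\newcommand{\bk}{\mathbf k}
\newcommand{\pe}{p_{\mathrm{ell}}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Maximal averages without transversality]{Maximal averages over surfaces in $\R^3$ without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the critical exponent for $L^p$ boundedness of the maximal function given by the dilates of an arbitrary real analytic surface in $\R^3$. The tangent planes may pass through the origin. We prove that the exponent is found by testing on ellipsoids and that it is rational when finite. For $3/2<p\le 2$ we obtain a frequency localized version for every smooth one-parameter family of surfaces. We also show, in all dimensions, that $p>2$ suffices near a nontransversal point of an analytic hypersurface. The proofs use o-minimality, the trilinear restriction estimate, and local smoothing in the plane.
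\end{abstract}

\maketitle

\section{Introduction}

Since the theorems of Stein \cite{St} and Bourgain \cite{B} on spheres and circles, a basic problem has been to decide on which $L^p$ spaces the maximal function of a given hypersurface is bounded. Let $S\subset\R^d$ be a smooth hypersurface, and let $\mu=\varrho\,dS$ with a density $0\le\varrho\in C_c^\infty(S)$. Writing $\mu_t$ for the image of $\mu$ under $x\mapsto tx$, we set
\[
\cM f=\sup_{t>0}|\mu_t*f|,\qquad \cM_cf=\sup_{1\le t\le2}|\mu_t*f|.
\]
The critical exponent $p_c(x^0)$ at $x^0\in S$ is the infimum of those $p\ge1$ for which $\cM$ is bounded on $L^p$ for all densities supported in some neighborhood of $x^0$. We call $x^0$ \emph{transversal} if the affine tangent plane at $x^0$ misses the origin.

In $\R^3$ the transversal case has been studied in depth. Ikromov--Kempe--M\"uller \cite{IKM} treated points of height at least $2$, and Buschenhenke--Dendrinos--Ikromov--M\"uller \cite{BDIM} treated the other points at which both principal curvatures vanish. Buschenhenke--Ikromov--M\"uller \cite{BIM} handled the remaining analytic surfaces outside an exceptional class, whose prototype was settled in \cite{BDIM2}. They also conjectured that, under transversality, $p_c$ is governed by the intersections of $S$ with ellipsoids.

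Much less is known at nontransversal points. Zimmermann \cite{Z} proved $p_c(0)\le2$ for analytic surfaces through the origin. Recently Buschenhenke--Li--M\"uller--Wang \cite{BLMW} found $p_c(0)$ for a class of mixed homogeneous graphs which includes all the polynomial ones (see also \cite{LW} and references therein). As they point out, sharp results without transversality have been available only for surfaces through the origin. To our knowledge, the exponent for a general analytic surface was not known.

\subsection*{Analytic surfaces}
In this paper we remove the assumptions of transversality and homogeneity. If $\cM$ is bounded on $L^p$, then
\begin{equation}\label{test}
\|\cM_c\chi_T\|_p\le C|T|^{1/p}\quad\text{for every ellipsoid }T.
\end{equation}
This is a condition on areas alone, since $\cM_c\chi_T(x)=\sup_{1\le t\le 2}\mu(t^{-1}(x-T))$. We define $\pe(x^0)$ in the same way as $p_c(x^0)$, with \eqref{test} in place of boundedness.

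\begin{thm}\label{main}
Let $S\subset\R^3$ be a real analytic surface, and let $x^0$ be any point of $S$. Then
\[p_c(x^0)=\pe(x^0).\]
This number is rational, unless $S$ agrees near $x^0$ with a plane missing the origin, in which case it is infinite.
\end{thm}

At transversal points outside the exceptional class, $p_c$ is known from \cite{IKM,BDIM,BIM}; our concern is the nontransversal case. For the graphs in \cite{BLMW}, $p_c(0)$ is determined by the curves along which the Gaussian curvature vanishes. This fails in general: $p_c(0)$ can be arbitrarily close to $2$ even when the curvature vanishes only at the origin (Section \ref{sec5}). We do not address the endpoint $p=p_c$, and we do not give a formula in terms of Newton polyhedra.

The next result extends Zimmermann's theorem to all nontransversal points and to all dimensions.

\begin{thm}\label{two}
Let $S\subset\R^d$, $d\ge3$, be a real analytic hypersurface. If $x^0\in S$ is not transversal, then $p_c(x^0)\le2$.
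\end{thm}

\subsection*{Smooth surfaces and general families}
For $p\le2$ our argument needs neither analyticity nor isotropic dilations. Earlier results for nonisotropic dilations can be found in \cite{IS,Li}.

\begin{thm}\label{smooth}
Let $S\subset\R^3$ be a smooth surface whose Gaussian curvature vanishes nowhere to infinite order. Define $\mu_t$, $\cM$ and $\cM_c$ by the dilations $(t^{a_1}x_1,t^{a_2}x_2,t^{a_3}x_3)$, where $a_i>0$. Let $3/2\le p_0\le2$. If \eqref{test} holds with $p=p_0$ for every density, then $\cM$ is bounded on $L^p$ for every $p>p_0$ and every density.
\end{thm}

This follows from our main estimate, which has no curvature hypothesis. Given a smooth map $\Phi:[0,1]^2\times[0,1]\to\R^3$, we put
\[
Mf(x)=\sup_{0\le t\le1}\Big|\int_{[0,1]^2}f(x-\Phi(y,t))\,dy\Big|,\qquad
\fT_p(\lambda)=\sup_T\frac{\|M\chi_T\|_p}{|T|^{1/p}},
\]
where $T$ runs over the ellipsoids with all semiaxes at least $\lambda^{-1}$.

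\begin{thm}\label{single}
Let $3/2<p\le2$ and $\epsilon>0$. If $\lambda\ge1$ and $\supp\widehat f\subset\{|\xi|\le\lambda\}$, then
\[\|Mf\|_p\le C_{\Phi,p,\epsilon}\,\lambda^\epsilon\,\fT_p(\lambda)\|f\|_p.\]
\end{thm}

This is sharp up to the factor $\lambda^\epsilon$, because each such $\chi_T$ is dominated by an admissible $f$ of comparable norm.

\subsection*{The method}
Our argument resembles in outline the one which J.~Lee and S.~Lee \cite{LL} used for tori. They remove the supremum in each parameter at the rate at which the average actually oscillates in that parameter, and this rate may be far below the spatial frequency. They then cut frequency space into sectors on which the operator is simple, and reassemble the sectors by an inequality for a cone in $\R^3$. The first step is what a nontransversal surface requires. In the second step their cone is read off from a Bessel expansion, which has no counterpart for a general surface.

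We find the cones differently. By Plancherel's theorem, testing on $T$ gives the right $L^2$ bound at most frequencies of the polar ellipsoid of $T$. We show that the other frequencies lie in a small set of bounded complexity, and so near a few cones. We test on the ellipsoids dual to the sectors of those cones, and repeat. The complexity bound adapts the stationary set method of Basu--Guo--Zhang--Zorin-Kranich \cite{BGZZ}.

To reassemble the sectors we use, in place of the decoupling in \cite{LL}, local $L^2$ averages over the wave envelopes of Guth--Wang--Zhang \cite{GWZ}. These were applied to maximal averages in \cite{BDIM2}. We need only an $L^3$ version, which comes from the argument of Bourgain--Guth \cite{BG} as used for the cone by Lee--Vargas \cite{LV}. The envelopes are again ellipsoids, so they are controlled by a second use of \eqref{test}.

\subsubsection*{Organization of the paper}
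Section \ref{sec2} contains estimates for multipliers supported near cones. We prove Theorem \ref{single} in Section \ref{sec3}, and Theorems \ref{smooth} and \ref{two} in Section \ref{sec4}. In Section \ref{sec5} we study the condition \eqref{test} and prove Theorem \ref{main}.

\subsection*{Notation}
The unit ball is $B$, and ellipsoids are centered at the origin. For an interval $I$, $CI$ is its concentric dilate. The norm of a Hilbert space $\cH$ is written $|\cdot|$. For an $\cH$-valued function $m$, $\|m\|_{M_p}$ is the norm of $m(D):L^p\to L^p(\cH)$. We fix nonnegative semialgebraic $C^4$ functions $\varphi$ on $\R^3$ and $\varphi_1$ on $\R$ which are radial, have integral $1$, and are supported within $10^{-2}$ of the origin. Their Fourier transforms exceed $1/2$ on the ball of radius $20$. We also fix an even $\zeta\in C_c^\infty(-1,1)$ with $\zeta\ge0$ and $\int\zeta=1$, and $\beta\in C_c^\infty(1/4,4)$ with $0\le\beta\le1$ and $\beta=1$ on $[1/2,2]$.

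\section{Estimates for multipliers near a cone}\label{sec2}

In Sections \ref{sec2} and \ref{sec3} we fix $3/2<p\le2$ and $0<\eta<10^{-2}$, and $\lambda$ is large. Implicit constants may depend on $p$ and $\eta$, but not on $\lambda$.

\subsection{Tame sets}
\emph{Definable} means definable in the o-minimal structure $\R_{\rm an,exp}$, and \emph{subanalytic} means globally subanalytic. We use the following facts. For (a) and (b) see \cite{DM}; (c) is the main theorem of \cite{CM}.
\begin{itemize}
\item[(a)] The semialgebraic, subanalytic and definable classes are each closed under finite Boolean operations, projections, composition, differentiation and suprema. For a family of subsets of $\R$ in one of these classes, the number of components is bounded, and the length is a function of the same class.
\item[(b)] In a definable family, a function of one variable is $C^2$ and monotone on each of boundedly many intervals. A bounded planar set is a disjoint union of boundedly many points, segments, graphs, and bands $\{s\in I,\ g(s)<z<g_+(s)\}$. The pieces again form definable families.
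\item[(c)] Call a function \emph{constructible} if it is a finite sum of finite products of subanalytic functions and logarithms of positive subanalytic functions. Such functions are definable. If $F(a,x)$ is constructible and integrable in $x$ for all $a$, then $\int F(a,x)\,dx$ is constructible.
\end{itemize}
We call a set or function \emph{tame} if it belongs to a definable family which does not depend on $\lambda$. Numbers such as $\lambda$ and $\lambda^\eta$ may occur as parameters of the family.

An \emph{arc} is a pair $(I,g)$, where $I\subset[-2,2]$ is an interval with $|I|\ge\lambda^{-10}$, $g\in C^2(\R)$, $|g|\le3$ on $I$, and
\[\kappa\le|g''|\le3\kappa\quad\text{on }\R\]
for some $0<\kappa\le\lambda^{20}$. It follows that $\kappa|I|^2\lesssim1$ and that $|g|+|I||g'|\lesssim1$ on $5I$. A \emph{strip} is a set
\[\Sigma=\{(s,z):s\in I,\ |z-g(s)|\le w\},\qquad \lambda^{-10}\le w\lesssim1,\]
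where $(I,g)$ is an arc. We call the arc and the strip tame if $g$ is tame. Let $Q=[-2,2]^2$.

\begin{lem}\label{cover}
$(i)$ Let $g_*$ be a tame function on an interval, with graph in $Q$. Apart from a set of length $O(\lambda^{-10}\log\lambda)$, its domain splits into $O(\log\lambda)$ intervals $I$, on each of which $g_*=g+O(\lambda^{-10})$ for a tame arc $(I,g)$.

$(ii)$ Apart from a set of area $O(\lambda^{-9})$, a tame set $\Omega\subset Q$ is a disjoint union of $O(\log^2\lambda)$ tame sets, each contained in a tame strip $\Sigma$ with $|\Sigma|\lesssim|\Omega|$.
\end{lem}

\begin{proof}
For $(i)$, split the domain into intervals on which $g_*$ is $C^2$ and $|g_*''|$ is at most $\lambda^{-10}$, exceeds $\lambda^{20}$, or has a fixed dyadic size in between. Intervals of the second kind have length $O(\lambda^{-10})$, since $g_*$ is bounded. Discard these and all intervals shorter than $\lambda^{-10}$. On intervals of the first kind add $\lambda^{-10}s^2$ to $g_*$. On each remaining interval the second derivative has limits at the endpoints by (b), and we extend it by constants.

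For $(ii)$, it suffices to consider a band $\{g_*<z<g_+\}$. Discard the part where $g_+-g_*<\lambda^{-10}$. Split the rest into $O(\log\lambda)$ bands on which $g_+-g_*\sim w_0$ for a dyadic $w_0$. Apply $(i)$ to each of them and take $w=Cw_0$.
\end{proof}

\subsection{Reassembling the sectors}
For $\xi_3>0$ we write $s=\xi_1/\xi_3$ and $z=\xi_2/\xi_3$. For $\Omega\subset\R^2$ let
\[\Gamma(\Omega)=\{\xi:\lambda/4\le\xi_3\le4\lambda,\ (s,z)\in\Omega\}.\]
Given a strip $\Sigma$, set $\sigma=\min\{|I|,(w/\kappa)^{1/2}\}\ge\lambda^{-15}$. For $u\in3I$ and $\ell\ge\sigma$ define
\begin{gather*}
\theta_u=\{(s,z):|s-u|\le\sigma,\ |z-g(s)|\le2w\},\\
L_{u,\ell}\,\xi=\frac{\xi_3}\lambda\Big(\frac{s-u}\ell,\ \frac{\sigma^2}{\ell^2w}\big(z-g(u)-g'(u)(s-u)\big),\ 1\Big).
\end{gather*}
The maps $L_{u,\ell}$ are linear. We put $L_u=L_{u,\sigma}$ and $T_u=L_u^\top B$. Since $\sigma^2|g''|\le3w$ and $\|L_u^{-1}\|\lesssim\lambda$, we have
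\begin{equation}\label{Lu}
1/4\le|L_u\xi|\le20\quad\text{on }\Gamma(\theta_u),\qquad T_u\supset(C\lambda)^{-1}B.
\end{equation}
We say that $a_u$ is \emph{adapted to $\theta_u$} if it is supported in $\Gamma(\theta_u)$ and $|\partial^\alpha(a_u\circ L_u^{-1})|\le C_\alpha\lambda^{\eta|\alpha|}$ for all $\alpha$. Then $\|a_u^\vee\|_1\lesssim\lambda^{4\eta}$, and the integral of $|a_u^\vee|$ outside $\lambda^{2\eta}T_u$ is $O(\lambda^{-N})$ for every $N$.

\begin{prop}\label{glue}
For $u\in3I$, let $a_u$ be adapted to $\theta_u$, and let $K_u$ be an $\cH$-valued measure of total variation $O(\lambda^3)$ carried by a set $W_u$. Let $A\ge\lambda^{-200}$ and $Z\ge1$, and suppose that
\begin{itemize}
\item[$(i)$] $\sigma^{-1}\int_{3I}|a_u(\xi)\widehat{K_u}(\xi)|\,du\le A$ for every $\xi$;
\item[$(ii)$] for every ellipsoid $U$, the set $U+\bigcup_{u:\,T_u\subset U}W_u$ has outer measure at most $Z|U|$.
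\end{itemize}
Then
\[\Big\|\sigma^{-1}\int_{3I}a_u\widehat{K_u}\,du\Big\|_{M_p}\lesssim\lambda^{2\eta}AZ^{\frac1p-\frac12}.\]
\end{prop}

We use the theorem of Bennett--Carbery--Tao \cite[Theorem 1.16 and Lemma 2.2]{BCT} in the following form. Take three bounded surface patches in $\R^3$ with bounded $C^2$ norms, whose normals at any three points, one from each patch, have determinant bounded away from zero. If $\widehat{F_i}$ is supported within $O(R^{-1})$ of the $i$-th patch, then for every ball $U$ of radius $\sim R$
\begin{equation}\label{bct}
\int_U|F_1F_2F_3|\le C_\epsilon R^\epsilon|U|^{-1/2}\prod_{i=1}^3\|F_i\|_2.
\end{equation}
The constant depends only on $\epsilon$ and the stated bounds. The form of \eqref{bct} is invariant under linear changes of variables.

\begin{proof}[Proof of Proposition \ref{glue}]
For an interval $J\subset3I$ let $m_J=\sigma^{-1}\int_Ja_u\widehat{K_u}\,du$. Take $F\in L^2(\cH)$ with $\|F\|_\infty\le1$, and put $H_J=m_J(D)^*F$. By $(i)$, for any family of disjoint intervals,
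\begin{equation}\label{orth}
\sum_J\|H_J\|_2^2\le A^2\|F\|_2^2.
\end{equation}
We shall prove
\begin{equation}\label{L3}
\|H_{3I}\|_3^3\lesssim\lambda^{6\eta}A^3Z^{1/2}\|F\|_2^2.
\end{equation}
This is an $L^{3,1}$--$L^3$ bound for the adjoint operator. Real interpolation with \eqref{orth} and duality then give the proposition.

Fix a radial Schwartz function $\Xi$ with $\Xi\ge1$ on $B$ and $\supp\widehat\Xi\subset B$. For an ellipsoid $U=\mathsf AB$ let $\Xi_{y,U}(x)=\Xi(\mathsf A^{-1}(x-y))$. If $T_u\subset U$ for all $u\in J$, then
\begin{equation}\label{local}
\sup_y\|\Xi_{y,U}H_J\|_2\lesssim\lambda^{3\eta}A(Z|U|)^{1/2}.
\end{equation}
Indeed, $\|H_J\|_\infty\lesssim\lambda^{20}$, so the complement of $y+\lambda^{2\eta}U$ contributes $O(\lambda^{-N}|U|^{1/2})$. On $y+\lambda^{2\eta}U$, the function $H_J$ changes by $O(\lambda^{-N})$ if we restrict $F$ to a measurable set containing $y+2\lambda^{2\eta}U+\bigcup_{u\in J}W_u$. By $(ii)$ there is such a set of measure $O(\lambda^{6\eta}Z|U|)$. Hence \eqref{local} follows from \eqref{orth}.

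Let $J$ have center $u$ and length $\ell\ge\sigma$, and put $R=(\ell/\sigma)^2$. The map $L_{u,\ell}$ takes $\Gamma(\theta_{u'})$, $u'\in J$, into the $O(R^{-1})$-neighborhood of the cone $\{r(s,\tilde g(s),1):r\sim1\}$, where
\[\tilde g(s)=\frac{\sigma^2}{\ell^2w}\big(g(u+\ell s)-g(u)-g'(u)\ell s\big).\]
Here $|\tilde g''|\le3$, and $|\tilde g''|\ge1$ if $\sigma<|I|$. For $u'=u+\ell s'\in J$ we have
\[
L_{u'}L_{u,\ell}^{-1}\xi=\big(R^{1/2}(\xi_1-s'\xi_3),\ R\,[\xi_2-\tilde g(s')\xi_3-\tilde g'(s')(\xi_1-s'\xi_3)],\ \xi_3\big).
\]
This map has norm $O(R)$. Therefore $U_J:=CR\,L_{u,\ell}^\top B$ contains $T_{u'}$ for all $u'\in J$.

Let $n$ be a large integer. Starting from $3I$, divide each interval into $n$ equal children, and stop when the length is less than $n\sigma$. For a terminal interval $J$ we have $R\le n^2$, so Bernstein's inequality and \eqref{local} give $\|H_J\|_\infty\lesssim\lambda^{3\eta}AZ^{1/2}$. Thus
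\begin{equation}\label{narrow}
\|H_J\|_3^3\lesssim\lambda^{3\eta}AZ^{1/2}\|H_J\|_2^2.
\end{equation}

Now let $J$ be nonterminal, so that $\sigma<|I|$. Call three children \emph{separated} if their mutual distances are at least $3|J|/n$. Any nine children contain a separated triple. At each point consider the children $J'$ with $|H_{J'}|\ge n^{-1}\max_{J''}|H_{J''}|$. According as there are at most eight of them or at least nine, $|H_J|^3$ is bounded by the first or the second term in
\begin{equation}\label{bg}
|H_J|^3\le9^3\sum_{J'}|H_{J'}|^3+n^6\sum_{\rm separated}|H_{J_1}H_{J_2}H_{J_3}|.
\end{equation}
On $\supp\widehat{H_{J_i}}$ we have $s\in3J_i$. The normals to the cone are $(-\tilde g'(s),1,s\tilde g'(s)-\tilde g(s))$. The points $(\tilde g',s\tilde g'-\tilde g)$ lie on a graph with second derivative $1/\tilde g''$. Hence the determinant of three normals is comparable to $\prod_{i<j}|s_i-s_j|$, which is $\gtrsim n^{-3}$ for a separated triple.

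Cover $\R^3$ by boundedly overlapping translates $y+U_J$, and apply \eqref{bct} to the functions $\Xi_{y,U_J}H_{J_i}$. We use \eqref{local} for the first factor and the Cauchy--Schwarz inequality in $y$ for the other two. This gives
\begin{equation}\label{broad}
\int|H_{J_1}H_{J_2}H_{J_3}|\le C_n\lambda^{4\eta}AZ^{1/2}\|H_{J_2}\|_2\|H_{J_3}\|_2.
\end{equation}
There are $O(1+\log\lambda/\log n)$ generations. Choose $n=n(\eta)$ so large that the factors $9^3$ accumulate to $O(\lambda^\eta)$. Iterating \eqref{bg}, and summing \eqref{narrow} and \eqref{broad} in each generation by \eqref{orth}, we obtain \eqref{L3}.
\end{proof}

\subsection{Rough cutoffs}
Proposition \ref{glue} also allows us to project onto the cone over a tame set.

\begin{lem}\label{cutoff}
For a tame $\Omega\subset Q$ there is a function $\tilde\chi_\Omega$ which agrees with $\chi_\Omega$ on $Q$ outside a set of area $O(\lambda^{-9})$ and satisfies $\|\tilde\chi_\Omega(s,z)\beta(\xi_3/\lambda)\|_{M_p}\lesssim\lambda^{3\eta}$.
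\end{lem}

\begin{proof}
By (b) and Lemma \ref{cover} $(i)$, it suffices to treat $O(\log\lambda)$ functions $\chi_I(s)\chi_{\{z>g(s)\}}$, where $(I,g)$ is an arc. Half-planes in $(s,z)$ correspond to half-spaces in $\xi$, whose characteristic functions are uniformly bounded in $M_p$. This takes care of the factor $\chi_I$.

Let $\sigma_k=2^{-k}|I|$ and $w_k=\kappa\sigma_k^2$. Let $g_0$ be the tangent line of $g$ at the center of $I$, and let $g_k=g*\sigma_k^{-1}\zeta(\cdot/\sigma_k)$ for $k\ge1$. On $5I$ we have $|(g_k-g)^{(j)}|\lesssim w_k\sigma_k^{-j}$ for $j=0,1$, and $|g_k^{(j)}|\lesssim w_k\sigma_k^{-j}$ for $j\ge2$. Set
\[\Theta_k(s,z)=\int_{-\infty}^{(z-g_k(s))/w_k}\zeta,\]
and let $k_1=O(\log\lambda)$ be the first $k\ge0$ with $w_k\le\lambda^{-10}$. Over $I$, the function $\Theta_{k_1}$ equals $\chi_{\{z>g(s)\}}$ outside a set of area $O(\lambda^{-10})$. The function $\Theta_0$ is an average of characteristic functions of half-planes.

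For $1\le k\le k_1$ consider the strip of width $w=Cw_k$, for which $\sigma\sim\sigma_k$. The functions
\[a_u=\zeta\big((s-u)/\sigma\big)(\Theta_k-\Theta_{k-1})\beta(\xi_3/\lambda)\]
are adapted to $\theta_u$, and $\sigma^{-1}\int_{3I}a_u\,du=(\Theta_k-\Theta_{k-1})\beta(\xi_3/\lambda)$ when $s\in I$. Apply Proposition \ref{glue} with $K_u$ the Dirac mass at $0$, $A\sim1$ and $Z=1$, and sum over $k$.
\end{proof}

\section{Frequency localized maximal estimates}\label{sec3}

In this section we prove Theorem \ref{single}. We write $\fT=\fT_p(\lambda)$. Testing on large balls shows that $\fT\ge1$.

\subsection{Reduction to a square function}
We may assume that $\Phi$ is a polynomial whose degree and coefficients are bounded by some $D_0$, provided our constants depend only on $D_0$, $p$ and $\epsilon$. To see this, divide $[0,1]^3$ into cubes of side $\tau\sim\lambda^{-\epsilon/6}$. On each cube replace $\Phi$ by a Taylor polynomial of degree $O(1/\epsilon)$, with error at most $\lambda^{-4}$. The averages change by $O((1+|\cdot|)^{-4}*|f|)$. The new averages of $\chi_T$ are dominated by the old averages of $\chi_{2T}$ if $T\supset\lambda^{-1}B$. Rescaling the cubes to $[0,1]^3$ and summing therefore costs $O(\tau^{-3})$. From now on the coefficients of $\Phi$ are among the parameters of our definable families.

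By a dyadic decomposition, and after permuting and reflecting coordinates, it is enough to estimate $M\tilde f$ for $\tilde f=\beta_0(D/\lambda)f$. Here $\beta_0$ is a fixed smooth function supported where $1/2\le\xi_3\le2$ and $(s,z)\in Q$.

In this section $\mu_t$ is the image of $dy$ under $\Phi(\cdot,t)$, and $\mu_t=\mu_1$ for $t\ge1$. Fix $x$, and put $G(t)=\mu_t*\tilde f(x)$ and $G_h(t)=h^{-1}\int_t^{t+h}G$. Then
\[
|G_{2h}(t)-G_h(t)|=\frac1{2h}\Big|\int_t^{t+h}\big(G(t'+h)-G(t')\big)dt'\Big|\le\Big(\frac1h\int_0^1|G(t'+h)-G(t')|^2dt'\Big)^{\frac12}.
\]
Also $|G_1|\le\int_0^2|G|$, and $|G-G_h|\lesssim(1+|\cdot|)^{-4}*|f|(x)$ when $h\sim\lambda^{-4}$. Both of these bounds have $L^p_x$ norm $O(\|f\|_p)$. So we fix a dyadic $h$ with $\lambda^{-4}\lesssim h\le1/2$ and consider the kernel
\[\bk=h^{-1/2}(\mu_{t+h}-\mu_t),\]
with values in $\cH=L^2([0,1],dt)$. There are $O(\log\lambda)$ values of $h$ and $\eta$ is arbitrary, so it suffices to prove, uniformly in $h$, that
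\begin{equation}\label{goal}
\|\bk*\tilde f\|_{L^p(\cH)}\lesssim\lambda^{8\eta}\fT\|f\|_p.
\end{equation}
Note that $|\widehat\bk(\xi)|\lesssim h^{-1/2}\min(1,h|\xi|)\le|\xi|^{1/2}$.

For an ellipsoid $T=L^\top B$ define $\varphi_T$ by $\widehat{\varphi_T}(\xi)=\widehat\varphi(L\xi)$. Then
\begin{equation}\label{point}
|\bk*\varphi_T(x)|\lesssim|T|^{-1}M\chi_T(x).
\end{equation}
Indeed, the continuous function $G(t)=\mu_t*\varphi_T(x)$ satisfies $0\le G\lesssim|T|^{-1}M\chi_T(x)$. By (b) and (c) it has boundedly many intervals of monotonicity. Hence
\[h^{-1}\int_0^1|G(t+h)-G(t)|^2dt\le\sup G\cdot\operatorname{Var}G\lesssim(\sup G)^2.\]

\subsection{A tame majorant for the multiplier}
To apply (c) again we need a subanalytic substitute for volume. For bounded $E\subset\R$ let $v(E)=|E|$. For bounded $E\subset\R^k$ with slices $E_{x_1}$, define inductively
\[v(E)=\sup_{r>0}\,r\,|\{x_1:v(E_{x_1})\ge r\}|.\]
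For subanalytic subsets of a fixed cube, the inequalities of Chebyshev and Kolmogorov give, by induction on $k$,
\begin{equation}\label{vol}
v(E)\le|E|\le C_\epsilon v(E)^{1-\epsilon},\qquad0<\epsilon<1.
\end{equation}
By (a), the function
\begin{equation}\label{vT}
v_T(x)=\sup_t\,v\big(\{y\in[0,1]^2:x-\Phi(y,t)\in T\}\big)
\end{equation}
is semialgebraic in $x$, $L$ and $\Phi$. It satisfies $v_T\le M\chi_T\le C_\epsilon v_T^{1-\epsilon}$.

Let $b$ run over the $O(1)$ numbers $\lambda^{-j\eta}$, $0\le j\le\lceil100/\eta\rceil$. We set
\[
W_{T,b}=\{b\le v_T<\lambda^\eta b\},\qquad K_{T,b}=\chi_{W_{T,b}}\,(\bk*\varphi_T),\qquad Z_b=(\fT/b)^p.
\]
Suppose that $T\supset(C\lambda)^{-1}B$. The definition of $\fT$ gives
\begin{equation}\label{weak}
|W_{T,b}|\le|\{M\chi_T\ge b\}|\lesssim Z_b|T|.
\end{equation}
Also, $\bk*\varphi_T$ is supported in $CB+T$, which has measure $O(\lambda^3|T|)$. Therefore \eqref{point} yields
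\begin{equation}\label{Kb}
\|K_{T,b}\|_1\lesssim\lambda^3,\qquad |T|\,\|K_{T,b}\|_2^2\lesssim\lambda^{3\eta}b^2Z_b,\qquad\Big\|\bk*\varphi_T-\sum_bK_{T,b}\Big\|_1\lesssim\lambda^{-90}.
\end{equation}

The multiplier $\widehat{K_{T,b}}$ oscillates and is not definable. The next lemma gives it a definable majorant with the same mean square bound.

\begin{lem}\label{major}
Let $T=L^\top B\supset(C\lambda)^{-1}B$. There is a function $\Psi_{L,b}\ge0$ on $\mathbb S^2$, constructible jointly in its argument and all parameters, such that $\int_{\mathbb S^2}\Psi_{L,b}\lesssim\lambda^{3\eta}b^2Z_b$ and
\[|\widehat{K_{T,b}}(\xi)|^2\lesssim\Psi_{L,b}(L\xi/|L\xi|)\quad\text{whenever }1/4\le|L\xi|\le20.\]
\end{lem}

\begin{proof}
Let $K(x,t)=|\det L|\,K_{T,b}(L^\top x,t)$, so that $\widehat K(L\xi)=\widehat{K_{T,b}}(\xi)$. For $\omega\in\mathbb S^2$ and $c\in\R$ put
\[
\mathcal R(\omega,c,t)=\int\varphi_1(c-x\cdot\omega)K(x,t)\,dx,\qquad
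\Psi_{L,b}(\omega)=\int_0^1\!\!\int\big(|\partial_c\mathcal R|^2+|\partial_c^2\mathcal R|^2\big)dc\,dt.
\]
By (c), the functions $K$, $\partial_c\mathcal R$, $\partial_c^2\mathcal R$ and $\Psi_{L,b}$ are constructible. The Fourier transform of $\mathcal R$ in $c$ is $\widehat{\varphi_1}(r)\widehat K(r\omega,t)$. By Plancherel's theorem, polar coordinates and \eqref{Kb},
\[
\int_{\mathbb S^2}\Psi_{L,b}\sim\int_{\mathbb S^2}\int_\R(1+r^2)|\widehat{\varphi_1}(r)|^2|\widehat K(r\omega)|^2r^2\,dr\,d\omega\lesssim\|K\|_2^2\lesssim\lambda^{3\eta}b^2Z_b.
\]
For fixed $\omega$ and $t$, the function $\partial_c\mathcal R$ has compact support and boundedly many intervals of monotonicity. So, for $1/4\le r\le20$,
\[
|\widehat K(r\omega,t)|\lesssim\int|\partial_c^2\mathcal R|\,dc\lesssim\sup_c|\partial_c\mathcal R|\lesssim\Big(\int\big(|\partial_c\mathcal R|^2+|\partial_c^2\mathcal R|^2\big)dc\Big)^{1/2}.
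\]
Squaring and integrating in $t$ finishes the proof.
\end{proof}

\subsection{The estimate on most of a strip}

\begin{prop}\label{most}
For every tame strip $\Sigma$ there are a tame set $E_\Sigma$ and a multiplier $m_\Sigma$ such that
\[|E_\Sigma|\lesssim\lambda^{-\eta}|\Sigma|,\qquad|m_\Sigma|\le|\widehat\bk|,\qquad\|m_\Sigma\|_{M_p}\lesssim\lambda^{4\eta}\fT,\]
and $m_\Sigma=\beta(\xi_3/\lambda)\widehat\bk$ on $\Gamma(\Sigma\setminus E_\Sigma)$.
\end{prop}

\begin{proof}
For $u\in3I$ define $\Psi_{u,b}(s,z)=\Psi_{L_u,b}(L_u\xi/|L_u\xi|)$ if $(s,z)\in\theta_u$, and $\Psi_{u,b}(s,z)=0$ otherwise. By Lemma \ref{major},
\[\iint\Psi_{u,b}\,ds\,dz\lesssim\sigma w\,\lambda^{3\eta}b^2Z_b.\]
Let $E$ be the set of $(s,z)$ such that, for some $b$,
\[\sup_{r>0}\,r\,|\{u\in3I:\Psi_{u,b}(s,z)\ge r\}|>\sigma\lambda^{4\eta}b^2Z_b.\]
This set is tame by (a). The left side is at most $\int_{3I}\Psi_{u,b}\,du$, so Chebyshev's inequality gives $|E|\lesssim\lambda^{-\eta}w|I|$. Since $\Psi_{u,b}(s,z)=0$ for $|u-s|>\sigma$, Kolmogorov's inequality gives
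\begin{equation}\label{good}
\sigma^{-1}\int_{3I}\Psi_{u,b}(s,z)^{1/2}\,du\lesssim\lambda^{2\eta}bZ_b^{1/2},\qquad(s,z)\notin E.
\end{equation}

Let $E_\Sigma$ be the $\lambda^{-\eta}$-neighborhood of $E$ in the coordinates $(s/\sigma,(z-g(s))/w)$. In these coordinates $E$ is a tame subset of a rectangle with sides $5|I|/\sigma$ and $4$. By (b), its boundary is covered by $O(1)$ monotone curves, each of length $O(|I|/\sigma)$. Hence $|E_\Sigma|\lesssim\lambda^{-\eta}w|I|$.

On $|s-u|\le2\sigma$ these coordinates are uniformly bi-Lipschitz equivalent to the affine coordinates
\[\big((s-u)/\sigma,\ (z-g(u)-g'(u)(s-u))/w\big).\]
In the latter, take the $C^{-1}\lambda^{-\eta}$-neighborhood of $\theta_u\cap(\Sigma\setminus E_\Sigma)$ and mollify its characteristic function at the same scale. For large $C$ we obtain a function $0\le\psi_u\le1$ which equals $1$ on $\theta_u\cap(\Sigma\setminus E_\Sigma)$ and vanishes both on $E$ and where $|z-g(s)|>2w$. By \eqref{Lu},
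\[a_u(\xi)=\zeta\big((s-u)/\sigma\big)\,\psi_u(s,z)\,\beta(\xi_3/\lambda)\big/\widehat\varphi(L_u\xi)\]
is adapted to $\theta_u$. We set
\[m_\Sigma=\sigma^{-1}\int_{3I}a_u\,\widehat{\varphi_{T_u}}\,\widehat\bk\,du.\]
The pointwise assertions about $m_\Sigma$ are clear.

By \eqref{Kb} and $\sigma\ge\lambda^{-15}$, the multiplier $m_\Sigma$ differs by $O(1)$ in $M_p$ from the sum over $b$ of
\[m_b=\sigma^{-1}\int_{3I}a_u\widehat{K_{T_u,b}}\,du.\]
We apply Proposition \ref{glue} to $m_b$. By Lemma \ref{major} and \eqref{good}, condition $(i)$ holds with $A=C\lambda^{2\eta}bZ_b^{1/2}$. For $(ii)$, let $T_u\subset U$, $x\in W_{T_u,b}$ and $x'\in U$. Then
\[M\chi_{2U}(x+x')\ge M\chi_{T_u}(x)\ge b.\]
So \eqref{weak}, applied to $2U$, gives $(ii)$ with $Z=CZ_b$. We conclude that $\|m_b\|_{M_p}\lesssim\lambda^{4\eta}bZ_b^{1/p}=\lambda^{4\eta}\fT$.
\end{proof}

\subsection{Proof of Theorem \ref{single}}
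Start with $\Omega=Q$, and decompose it by Lemma \ref{cover} $(ii)$. From each piece $\Omega'\subset\Sigma$ we keep $\Omega'\setminus E_\Sigma$. The set $\Omega'\cap E_\Sigma$ is tame and has area $O(\lambda^{-\eta}|\Omega|)$, and we repeat the procedure with this set in place of $\Omega$. We stop after $\lceil10/\eta\rceil$ generations. This number does not depend on $\lambda$, so all the sets which occur are tame.

We obtain $O(\log^{C}\lambda)$ disjoint tame sets $\Omega_i\subset\Sigma_i\setminus E_{\Sigma_i}$, where $C=C(\eta)$. They cover $Q$ apart from a set of area $O(\lambda^{-8})$. Let
\[m=\sum_im_{\Sigma_i}\,\tilde\chi_{\Omega_i}(s,z)\,\beta(\xi_3/\lambda).\]
By Proposition \ref{most} and Lemma \ref{cutoff}, $\|m\|_{M_p}\lesssim\lambda^{8\eta}\fT$.

The error $e=(\widehat\bk-m)\beta_0(\cdot/\lambda)$ is $O(\lambda)$ and vanishes outside a set of measure $O(\lambda^{-5})$. Thus $\|e(D)f\|_\infty\lesssim\|f\|_1$. For $f$ supported in a unit cube, this proves \eqref{goal} with the norm on the left taken over a fixed dilate of that cube. Finally, the kernel of $f\mapsto\bk*\tilde f$ is $O(|x|^{-4})$ for $|x|\ge C$. Summing over unit cubes gives \eqref{goal}. \qed

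\section{Global maximal estimates}\label{sec4}

Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections on $\R^d$. For a measure $\nu$ let $\mathcal N_p(\nu,\lambda)$ be the $L^p$ operator norm of $f\mapsto\sup_{1\le t\le2}|\nu_t*P_\lambda f|$. The following standard lemma rests on the bootstrap of Nagel--Stein--Wainger \cite{NSW}. The dilations may be nonisotropic.

\begin{lem}\label{global}
Let $1<p<\infty$. If $\mathcal N_p(\mu,\lambda)\lesssim\lambda^{-\epsilon}$ for some $\epsilon>0$, then $\cM$ is bounded on $L^p$.
\end{lem}

\begin{proof}
Restrict $t$ to finitely many intervals $[2^k,2^{k+1}]$, and let $A<\infty$ be the norm of the resulting operator. Let $P_{\lambda,k}$ be the conjugate of $P_\lambda$ by the dilation with parameter $2^k$, and put
\[S_{\lambda,k}f=\sup_{2^k\le t\le2^{k+1}}|\mu_t*P_{\lambda,k}f|.\]
Both $S_{1,k}f$ and $|P_{\lambda,k}f|$ are dominated by the strong maximal function of $f$. Hence $(f_k)\mapsto(S_{\lambda,k}f_k)$ has norm $O(A)$ on $L^p(\ell^\infty)$. By scaling it has norm $O(\lambda^{-\epsilon})$ on $L^p(\ell^p)$.

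For $\lambda\ge2$ take $f_k=\tilde P_{\lambda,k}f$, where $\tilde P_{\lambda,k}$ is a slightly enlarged projection. By the Littlewood--Paley inequality, $\|(f_k)\|_{L^p(\ell^2)}\lesssim\|f\|_p$ uniformly in $\lambda$. For $p\ge2$ this gives $A\lesssim1$. For $p<2$, interpolation gives $A\lesssim1+\sum_\lambda\lambda^{-\epsilon p/2}A^{1-p/2}$, and again $A\lesssim1$.
\end{proof}

Choose an integrable $W$ with $W(x)\gtrsim(1+|x|)^{-d-1}$ and $\supp\widehat W\subset B$. Then
\begin{equation}\label{pos}
|P_\lambda f|\lesssim\lambda^dW(\lambda\,\cdot)*|f|,
\end{equation}
and the right side has Fourier support in $\lambda B$. Consequently, a maximal estimate for a positive measure $\mu^\circ$, valid for functions with Fourier support in $\lambda B$, bounds $\mathcal N_p(\nu,\lambda)$ whenever $0\le\nu\lesssim\mu^\circ$.

Both proofs below use the following splitting. Let $\Delta$ be a smooth function on $S$ which vanishes nowhere to infinite order, so that $\mu\{|\Delta|\le r\}\lesssim r^\gamma$ for some $\gamma>0$. Take $\psi\in C_c^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. For a small $\epsilon_1>0$ set
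\[r=\lambda^{-\epsilon_1},\qquad\mu''=\psi(\Delta/r)\mu,\qquad\mu'=\mu-\mu''.\]
Then $\mathcal N_\infty(\mu'',\lambda)\lesssim r^\gamma$. By interpolation,
\begin{equation}\label{small}
\mathcal N_p(\mu'',\lambda)\lesssim r^{\gamma(1-p_0/p)}\mathcal N_{p_0}(\mu'',\lambda)^{p_0/p},\qquad p>p_0.
\end{equation}

\subsection{Proof of Theorem \ref{smooth}}
Since $\cM_c\chi_T$ is bounded uniformly in $T$, \eqref{test} persists when $p$ increases. So we may assume $p_0>3/2$. By a partition of unity we may assume $\mu\lesssim\mu^\circ$, where $\mu^\circ$ is the image of Lebesgue measure on $[0,1]^2$ under a parametrization of a piece of $S$. The measure $\mu^\circ$ is dominated by one with a smooth density, so it satisfies \eqref{test}. By Theorem \ref{single} and \eqref{pos}, $\mathcal N_{p_0}(\mu'',\lambda)\le C_\epsilon\lambda^\epsilon$ for every $\epsilon>0$. Thus \eqref{small} gives power decay for $\mu''$, whatever the choice of $\epsilon_1$.

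We take $\Delta$ to be the Gaussian curvature. The stationary phase method, applied on patches of diameter $r^2$, gives
\[|\widehat{\mu'}(\xi)|+|\nabla\widehat{\mu'}(\xi)|\lesssim r^{-C}|\xi|^{-1}.\]
By Sobolev embedding in $t$, we get $\mathcal N_2(\mu',\lambda)\lesssim r^{-C}\lambda^{-1/2}$ and $\mathcal N_1(\mu',\lambda)\lesssim\lambda$. Also $\mathcal N_\infty(\mu',\lambda)\lesssim1$. Since $p>3/2$, interpolation gives power decay for $\mathcal N_p(\mu',\lambda)$ when $\epsilon_1$ is small. Lemma \ref{global} completes the proof. \qed

\subsection{Proof of Theorem \ref{two}}
After a rotation we may write $S=\{(y,\phi(y))\}$ near $x^0=(y^0,0)$, with $\phi(y^0)=0$ and $\nabla\phi(y^0)=0$.

First suppose that no point near $x^0$ is transversal. Then
\begin{equation}\label{cone}
p_c(x^0)=1.
\end{equation}
If $\phi\equiv0$, this is the Hardy--Littlewood maximal theorem. Otherwise, the radial vector field is tangent to $S$. So there are $a>1$ and a measure $\nu$ on $S$ with a smooth density such that $\mu_t\lesssim\nu$ for $1\le t\le a$. Hence $\cM f\lesssim\sup_k\nu_{a^k}*|f|$. Since $S$ is of finite type, $\widehat\nu$ has power decay, and this lacunary operator is bounded for all $p>1$ by \cite{DR}.

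From now on we assume that $S$ is connected and has transversal points.

\subsubsection*{The $L^2$ estimate}
We apply \L ojasiewicz's gradient inequality to $\phi$ and its first derivatives, all of which vanish at $y^0$. On a small closed cube centered at $y^0$ we get
\begin{equation}\label{loj}
|\phi|+|\nabla\phi|\lesssim|D^2\phi|,\qquad|\nabla\phi|\le1/2.
\end{equation}
Let $\mu^\circ$ be the measure $dy$ on the graph over this cube. We claim that
\begin{equation}\label{slab}
\mu^\circ\{x:|x\cdot\xi-c|\le1\}\lesssim(1+|c|)^{-1/2},\qquad\xi\in\R^d,\ c\in\R.
\end{equation}
Indeed, for $F(y)=(y,\phi(y))\cdot\xi-c$ we have
\[c=-F+y\cdot\nabla F+\xi_d(\phi-y\cdot\nabla\phi).\]
By \eqref{loj}, $|c|\lesssim|F|+|\nabla F|+|D^2F|$. So, if $|c|$ is large, at each point of $\{|F|\le1\}$ we have $|\partial_e^jF|\gtrsim|c|$ for some $j\in\{1,2\}$ and some $e$ in a fixed finite set of directions. By (a), the set corresponding to a given $(j,e)$ meets each line parallel to $e$ in $O(1)$ intervals. Each of these has length $O(|c|^{-1/j})$, and \eqref{slab} follows.

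For $|\xi|\le\lambda$, $\lambda\ge2$, let $\mathcal R_\xi(c)=\int\varphi_1(c-x\cdot\xi)\,d\mu^\circ(x)$. This function is supported in $|c|\lesssim\lambda$, and $|\mathcal R_\xi|+|\mathcal R_\xi'|\lesssim(1+|c|)^{-1/2}$ by \eqref{slab}. By (b) and (c) it has $O(1)$ intervals of monotonicity. Hence $\int_{1+|c|\sim2^j}|\mathcal R'_\xi|\lesssim2^{-j/2}$, and therefore
\[\int(1+|c|)|\mathcal R_\xi'(c)|^2\,dc\lesssim\log\lambda.\]
Let $\supp\widehat f\subset\lambda B$, and let $G(\cdot,c)$ have Fourier transform $\mathcal R'_\xi(c)\widehat f(\xi)$. Then
\[it\,\widehat{\varphi_1}(t)\,\mu_t^\circ*f=\int e^{-itc}G(\cdot,c)\,dc.\]
The Cauchy--Schwarz inequality with weight $1+|c|$ and Plancherel's theorem give $\|\sup_{1\le t\le2}|\mu_t^\circ*f|\|_2\lesssim\log\lambda\,\|f\|_2$. By \eqref{pos}, for densities supported close to $x^0$,
\begin{equation}\label{L2}
\mathcal N_2(\mu',\lambda)+\mathcal N_2(\mu'',\lambda)\lesssim\log\lambda.
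\end{equation}

\subsubsection*{Decay in $L^6$}
As in the introduction of \cite{LL}, we slice $S$ by $2$-planes through the origin. By analyticity there is a transversal point $x\in S$, with normal $\mathbf n$, at which the second fundamental form is not zero. As $e$ varies near $e_d$, the vectors $x-\frac{x\cdot\mathbf n}{e\cdot\mathbf n}e$ fill an open subset of the tangent space at $x$. So for some such $e$ the section of $S$ by $\operatorname{span}(x,e)$ is curved at $x$. Apply the linear map which fixes $\{x_d=0\}$ and takes $e$ to $e_d$. We may then assume that
\[\Delta(y)=\langle D^2\phi(y)y,y\rangle\]
is not identically zero. We use this analytic function in the splitting of $\mu$.

We need the local smoothing estimate of Mockenhaupt--Seeger--Sogge \cite{MSS}. There are $\epsilon_0>0$ and $N$ such that, for $g$ in a fixed $C^N$ neighborhood of $u^2/2$, $a\in C_c^\infty(-1,1)$ and $\Lambda\ge1$,
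\begin{equation}\label{mss}
\Big\|\int F\big(x-t(u,g(u))\big)a(u)\,du\Big\|_{L^6(\R^2\times[1,2])}\lesssim\|a\|_{C^N}\Lambda^{-\frac16-\epsilon_0}\|F\|_6
\end{equation}
whenever $\widehat F$ is supported in $\{|\xi|\ge\Lambda\}$.

By \eqref{loj}, $\widehat{\mu'}$ and its derivatives are $O((r|\xi|)^{-N'})$ for every $N'$ in the region $|\xi_d|\le|\xi|/2$. So it is enough to consider $f$ with $|\xi_d|\sim|\xi|\sim\lambda$ on $\supp\widehat f$. Polar coordinates in $y$ express $\mu'$ as an average of measures on the plane curves $\rho\mapsto(\rho\omega,\phi(\rho\omega))$. Their densities are smooth at scale $r$, and $|\partial_\rho^2\phi(\rho\omega)|\gtrsim r$ on their supports.

Cut these curves into pieces of length $r^2$. Each piece is brought to the form in \eqref{mss} by an affine map whose coefficients, and those of its inverse, are $O(r^{-C})$. The linear part commutes with dilations, and the translation does not affect the $L^6_{x,t}$ norm. Applying \eqref{mss} with $\Lambda=r^C\lambda$ on each plane parallel to $\operatorname{span}(\omega,e_d)$, we obtain
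\[\|\mu_t'*f\|_{L^6(\R^d\times[1,2])}\lesssim r^{-C}\lambda^{-\frac16-\epsilon_0}\|f\|_6.\]
The same argument applies to $\lambda^{-1}\partial_t(\mu'_t*f)$. By Sobolev embedding in $t$, $\mathcal N_6(\mu',\lambda)\lesssim r^{-C}\lambda^{-\epsilon_0}$.

Take $\epsilon_1$ small, and interpolate with \eqref{L2} or the trivial $L^\infty$ bound. This gives power decay of $\mathcal N_p(\mu',\lambda)$ for $2<p<\infty$. The same holds for $\mu''$ by \eqref{small} and \eqref{L2}. Lemma \ref{global} now applies. \qed

\section{The testing condition and sharpness}\label{sec5}

In this section $S\subset\R^3$ is analytic and the dilations are isotropic.

\subsection{Necessary conditions}
Suppose that \eqref{test} holds and that $\varrho>0$ at some transversal point. Near that point the map $(t,x)\mapsto tx$ is a local diffeomorphism from $(1,2)\times S$ to $\R^3$, and $\cM_c\chi_{2\delta B}(tx)\ge\mu(x+\delta B)\gtrsim\delta^2$. Hence
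\begin{equation}\label{nec1}
p\ge3/2.
\end{equation}

Next let $\Pi$ be a plane missing the origin, and let $\Pi_\delta$ be its $\delta$-neighborhood. Take $T$ parallel to $\Pi$, with semiaxes $C,C,C\delta$. Then $\cM_c\chi_T\ge\mu(\Pi_\delta)$ on a fixed open subset of $\bigcup_{1\le t\le2}t\Pi$, so
\begin{equation}\label{nec2}
\mu(\Pi_\delta)\lesssim\delta^{1/p}.
\end{equation}
If the Gaussian curvature vanishes identically, the tangent plane $\Pi$ at a generic point touches $S$ along a segment. Then $\mu(\Pi_\delta)\gtrsim\delta^{1/2}$, and \eqref{nec2} forces $p\ge2$. In particular, the cylinder $x_3=x_1^2$ shows that Theorem \ref{two} is sharp.

\subsection{Proof of Theorem \ref{main}}
Clearly $\pe(x^0)\le p_c(x^0)$. If no point near $x^0$ is transversal, both equal $1$ by \eqref{cone}. For a plane missing the origin, both are infinite by \eqref{nec2}. In the other cases $\pe(x^0)\ge3/2$ by \eqref{nec1}.

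If $\pe(x^0)<2$, the Gaussian curvature is not identically zero near $x^0$. Being analytic, it vanishes nowhere to infinite order there. So Theorem \ref{smooth} gives $p_c(x^0)\le\pe(x^0)$.

Suppose that $\pe(x^0)\ge2$. If $x^0$ is not transversal, Theorem \ref{two} gives $p_c(x^0)\le\pe(x^0)$. If $x^0$ is transversal, the main theorem of \cite{IKM} gives $p_c(x^0)\le\max\{2,h\}$, where $h$ is the height of $S$ at $x^0$ in the sense of Varchenko. The definition of $h$ by Newton polyhedra gives $\mu(\Pi_\delta)\gtrsim\delta^{1/h}$ for the tangent plane $\Pi$ at $x^0$, provided $\varrho(x^0)>0$. Thus $\pe(x^0)\ge h$ by \eqref{nec2}. This proves the equality in all cases.

It remains to prove rationality when $S$ is not planar near $x^0$. Write $S$ as a graph, and let $\mu^r$ be the measure $dy$ on the graph over the square of side $r$ centered below $x^0$. Then $\pe(x^0)$ is the limit, as $r\to0$, of the infimum of those $p\ge1$ for which $\mu^r$ satisfies \eqref{test}. It is enough to test on $T\subset B$. Indeed, let $T'$ be obtained from $T$ by truncating its semiaxes at $1$. Then $T$ is covered by $O(|T|/|T'|)$ translates of $T'$, of which each unit ball meets $O(1)$, and $\cM_c$ is a local operator.

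Define $v_T$ as in \eqref{vT}, using the dilates of $\mu^r$ with $1\le t\le2$, and set
\[Z(r,b)=\sup_{T\subset B}|T|^{-1}v\big(\{x:v_T(x)\ge b\}\big).\]
Since $S$ is of finite type, $\mu^r(\Pi_\delta)\lesssim\delta^\gamma$ uniformly over all planes, for some $\gamma>0$. So only ellipsoids with $|T|\gtrsim b^C$ contribute. Thus $Z$ is finite, and it is subanalytic by (a). For each $r$ it is positive when $b$ is small. By \cite[Proposition 5.2]{Mi}, for each $r$ we have $Z(r,b)\sim b^{-q(r)}$ as $b\to0$, where $q(r)$ takes finitely many values, all rational.

By \eqref{vol}, the condition \eqref{test} implies $p\ge q(r)$. Conversely, \eqref{vol} and $|T|\gtrsim b^C$ give
\[|\{v_T\ge b\}|\lesssim\big(b^{-q(r)}|T|\big)^{1-\epsilon}\lesssim b^{-q(r)-C\epsilon}|T|.\]
Since $\cM_c\chi_T\lesssim v_T^{1-\epsilon}$, summation over dyadic $b$ gives \eqref{test} for $p>q(r)$. Therefore $\pe(x^0)=\max\{1,q(r)\}$ for all small $r$. \qed

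\subsection{An isolated zero of the curvature}
Let $n\ge10$ be even, and let $S$ be the graph of
\[\phi(y)=y_2^2+y_1^n+y_1^2y_2^{n-2}\]
near the origin. Since $\det D^2\phi\sim|y|^{n-2}$, the surface is strictly convex, and $p_c=3/2$ at every point other than the origin.

Consider the piece $|y_1|\le\delta$, $\delta\le y_2\le2\delta$. Near it we have $|\partial_1\phi|\lesssim\delta^{n-1}$ and $|\partial_2\phi|\lesssim\delta$. Let $T$ have semiaxes $C\delta$, $C\delta^{n-1}$, $C\delta^n$ along the coordinate axes. Then $\cM_c\chi_T(tx)\gtrsim\delta^n$ for $x$ in this piece and $1\le t\le2$. The map $(t,y)\mapsto t(y,\phi(y))$ is injective there, and its Jacobian is $t^2|\phi-y\cdot\nabla\phi|\sim\delta^2$. So the points $tx$ fill a set of measure $\sim\delta^4$, and \eqref{test} implies $\delta^{np+4}\lesssim\delta^{2n}$. We conclude that
\[p_c(0)\ge2-\frac4n>\frac32.\]
Thus a nontransversal point can have a larger critical exponent than all the points around it.

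\end{document}
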